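\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,esint,enumerate}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{assA}{Assumption (A)}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H^{n-1}}
\newcommand{\en}{\mathsf e_n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ve}{\varepsilon}

\title[Maximal regularity up to a no-slip boundary]{Maximal regularity up to a no-slip boundary\\ for shear-thickening Stokes systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the $p$-Stokes system with $p>2$ and no-slip boundary condition in a bounded $C^{1,1}$ domain of any dimension. We prove that a force in $L^q$ produces a stress and a pressure in $W^{1,q}$ up to the boundary, with a linear estimate. The admissible exponents form an explicit interval around $p'$, which in the plane is $1<q<2$. The viscosity may degenerate, and the constitutive law need not be isotropic or variational.
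\end{abstract}

\maketitle

\section{Introduction}

\subsection{Objectives}
This article concerns the global regularity of solutions to
\begin{equation}\label{eq:main}
-\dv A(Eu)+\nabla\pi=f,\quad \dv u=0\quad\text{in }\Omega\subset\R^n,\qquad u=0\quad\text{on }\partial\Omega .
\end{equation}
Here $n\ge2$, $Eu$ is the symmetric gradient of the velocity, $\pi$ is the pressure and $S=A(Eu)$ is the extra stress. The model is $A(z)=(\kappa+|z|)^{p-2}z$ with $p>2$ and $\kappa\ge0$. For $p=2$, Cattabriga's theorem \cite{Ca} says that each term of the equation is as integrable as the force. We establish its nonlinear counterpart, which for $\kappa=0$ reads
\begin{equation}\label{eq:goal}
\|\nabla S\|_{L^q(\Omega)}+\|\nabla\pi\|_{L^q(\Omega)}\approx\|f\|_{L^q(\Omega)} .
\end{equation}

For the $p$-Laplacian, local and global estimates of this kind with $q=2$ are due to Cianchi and Maz'ya \cite{CM}; see \cite{BCDM} for the system. Fractional versions appear in \cite{AKM,BDW}. De Filippis, Kuusi and Mingione \cite{DFKM} recently proved the interior estimate for scalar equations and $1<q<2+\sigma_0$. These arguments use pointwise identities for the full gradient or the scalar nature of the unknown. For the symmetric gradient without pressure, the interior $L^2$ estimate is known for restricted ranges of $p$, by work of Behn, Cianchi, Diening and Peng and of Iandoli, Sciunzi, Spadaro and Vuono; see \cite{ISSV}. For the same system, Behn and Diening \cite{BD} proved that $|Eu|^{(p-2)/2}Eu\in W^{1,2}(\Omega)$ when the data are more regular.

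With a pressure, the interior theory for forces in divergence form was developed in \cite{DK,DKS}. A no-slip wall causes a well-known further difficulty. Tangential difference quotients control the strain with the weight $(\kappa+|Eu|)^{p-2}$, whereas the pressure and the vorticity are recovered through inequalities that do not respect this weight. Accordingly, the boundary results of \cite{MNR,BKR} on second derivatives concern the nondegenerate model and lose integrability in the normal direction. As far as we know, \eqref{eq:goal} was open for $p>2$ and every $q$. In particular, the property $\pi\in W^{1,p'}(\Omega)$ has been a hypothesis in finite element error analysis \cite{BBDR}.

\subsection{Main results and their consequences}
Let $\Sym$ be the space of symmetric $n\times n$ matrices and $p'=p/(p-1)$.

\begin{assA}
There are $p>2$, $\kappa\ge0$ and $L\ge1$ such that $A\in C^1(\Sym,\Sym)$, $A(0)=0$, and for $z,w,\xi\in\Sym$
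\begin{gather*}
DA(z)\xi:\xi\ge L^{-1}(\kappa+|z|)^{p-2}|\xi|^2,\qquad |DA(z)|\le L(\kappa+|z|)^{p-2},\\
|DA(z)-DA(w)|\le L(\kappa+|z|)^{p-3}|z-w|\quad\text{if }0<|z-w|\le\tfrac12(\kappa+|z|).
\end{gather*}
\end{assA}

Throughout the paper the exponent $q$ satisfies
\begin{equation}\label{eq:q}
\max\Big\{1,\frac{np'}{n+p'}\Big\}<q<\frac{np'}{n-2+p'} .
\end{equation}
This interval contains $p'$ and lies in $(1,2)$. It equals $(1,2)$ if $n=2$, and it contains $3/2$ if $n=3$. The lower bound gives $L^q\subset W^{-1,p'}$. Hence for $f\in L^q(\Omega)$ monotone operator theory provides a unique weak solution $u\in W^{1,p}_0(\Omega,\R^n)$ of \eqref{eq:main}, with a pressure $\pi\in L^{p'}(\Omega)$ of mean zero.

\begin{theo}[Global maximal regularity]\label{thm}
Let $\Omega\subset\R^n$ be a bounded $C^{1,1}$ domain, and suppose that Assumption~{\rm(A)} and \eqref{eq:q} hold. If $f\in L^q(\Omega,\R^n)$, then the weak solution of \eqref{eq:main} satisfies $A(Eu),\pi\in W^{1,q}(\Omega)$ and
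\[
\|A(Eu)\|_{W^{1,q}(\Omega)}+\|\pi\|_{W^{1,q}(\Omega)}\le C\big(\|f\|_{L^q(\Omega)}+\kappa^{p-1}\big),\qquad C=C(n,p,q,L,\Omega).
\]
\end{theo}

The reverse inequality in \eqref{eq:goal} follows from the equation. We do not treat $p<2$, forces at or below the duality exponent, or the upper endpoint of \eqref{eq:q}, and we do not claim that this endpoint is optimal. The theorem applies to flows with inertia as follows.

\begin{coro}\label{cor}
Let $\Omega$, $A$ and $q$ be as in Theorem~\ref{thm}.
\begin{enumerate}[(i)]
\item If $n\in\{2,3\}$ and $f\in L^q(\Omega)$, then every divergence-free weak solution $u\in W_0^{1,p}(\Omega)$ of $u\cdot\nabla u-\dv A(Eu)+\nabla\pi=f$ has $A(Eu),\pi\in W^{1,q}(\Omega)$.
\item Let $n=3$, $p\ge12/5$ and $f\in L^2(\Omega\times(0,T))$. Let $u\in L^\infty(0,T;W_0^{1,p}(\Omega))$ be a divergence-free weak solution of $\partial_tu+u\cdot\nabla u-\dv A(Eu)+\nabla\pi=f$ with $\partial_tu\in L^2(\Omega\times(0,T))$. Then $A(Eu)$ and the mean-free pressure belong to $L^2(0,T;W^{1,q}(\Omega))$.
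\end{enumerate}
\end{coro}

The solutions in (ii) are those obtained by testing with $\partial_tu$, as in Ladyzhenskaya's theory \cite{La}. The degenerate Smagorinsky model $p=3$, $\kappa=0$ is covered for $1<q<9/5$.

\subsection{Methods}
At each scale we approximate $u$ twice: by a solution of the homogeneous nonlinear system, and by a solution of the system linearized at the mean strain. This pair of approximations, and the treatment of the Taylor remainder as a datum, come from the vectorial potential theory of Kuusi and Mingione \cite{KM} and of Chlebicka, Kim and Weidner \cite{CKW}. We use both on every ball. The first controls the oscillation of $V(Eu)$, defined below, and for $p>2$ this oscillation dominates the remainder in the second.

Since $C^{1,\alpha}$ estimates are not available for $n\ge3$, the excess decays only after averaging over centres. In the interior we sum the resulting inequalities with Dorronsoro's square function \cite{Do} and a weighted form of Mironescu's superposition estimate \cite{Mi}.

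The main point is the boundary. There we do not estimate normal derivatives directly. We show that a homogeneous solution with small tangential variation is close to a Poiseuille flow, whose excess decay is explicit. This needs Korn's inequality only with constant weights. Moreover, balls of radius $r$ centred on $\partial\Omega$ cover a volume of order $r$. This additional factor absorbs the force and the curvature.

Section~\ref{sec:comp} contains the two approximations and Section~\ref{sec:decay} the decay estimates. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}

\subsection{Notation}
We write $a\lesssim b$ if $a\le Cb$ with $C$ depending on $n,p,q,L$ and, where it appears, on $\Omega$. Further dependences are shown by subscripts. We put $a\odot b=\frac12(a\otimes b+b\otimes a)$, $x=(x',x_n)$, $\Delta_kg=g(\cdot+k)-g$, and
\[
(g)_U=\fint_Ug,\qquad \|g\|_{m,U}=\Big(\fint_U|g|^m\Big)^{1/m}.
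\]
Vectors of $\R^{n-1}$ are identified with tangential vectors of $\R^n$, and $\nabla'$ is the tangential gradient. A \emph{model domain} $D$ of radius $r$ is a ball $B_r(x)$ or a half-cube $Q_r^+(x')=(x'+(-r,r)^{n-1})\times(0,r)$. The concentric domain of radius $\theta r$ is $\theta D$. We denote by $\cW(D)$ the divergence-free fields in $W^{1,p}(D,\R^n)$, required to vanish on $\{x_n=0\}$ if $D$ is a half-cube, and we set $\cW_0(D)=\cW(D)\cap W_0^{1,p}$.

We fix $t$ with $\max\{1,np'/(n+p')\}<t<q$, and define
\begin{equation}\label{eq:eta}
s=\frac{2q}{p'},\qquad \eta=\min\Big\{q\Big(1-\frac2p\Big),\ 1-\frac qp,\ n-q-\frac{(n-2)q}{p'}\Big\}.
\end{equation}
By \eqref{eq:q} we have $0<\eta<1$.

\subsection{On the vector field}
Let $V(z)=(\kappa+|z|)^{(p-2)/2}z$ and $N_P(\xi)=(\kappa+|P|)^{p-2}|\xi|^2+|\xi|^p$. Both $A$ and $V$ are bijections of $\Sym$. Integrating $DA$ along segments gives the standard relations (see \cite{DE})
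\begin{gather}
(A(z)-A(w)):(z-w)\approx|V(z)-V(w)|^2\approx(\kappa+|z|+|w|)^{p-2}|z-w|^2\approx N_w(z-w),\label{eq:V}\\
|A(z)-A(w)|\approx(\kappa+|z|+|w|)^{p-2}|z-w|,\label{eq:A}\\
|V(z)-V(w)|^2\approx\big(\kappa^{p-1}+|A(z)|+|A(w)|\big)^{p'-2}|A(z)-A(w)|^2\lesssim|A(z)-A(w)|^{p'}.\label{eq:VA}
\end{gather}
We have $(\kappa+|z|)^{p-2}\lesssim(\kappa+|P|)^{p-2}+|z-P|^{p-2}$, and the same with $z$ and $P$ exchanged. Young's inequality therefore gives, for every $\ve>0$,
\begin{gather}
|A(z)-A(P)||\xi|\le\ve N_P(z-P)+C_\ve N_P(\xi),\label{eq:young}\\
\begin{aligned}
N_P(z-w)&\le\ve N_P(z-P)+C_\ve|V(z)-V(w)|^2,\\
|V(z)-V(w)|^2&\le\ve N_P(z-P)+C_\ve N_P(z-w).
\end{aligned}\label{eq:shift}
\end{gather}
In the same way, the Cauchy--Schwarz inequality gives for fields $z,w,g$ and constant $P$
\begin{equation}\label{eq:CS}
\int|A(z)-A(w)||g|\lesssim\|V(z)-V(w)\|_{L^2}\Big(\int N_P(z-P)+N_P(w-P)+N_P(g)\Big)^{1/2}.
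\end{equation}
The Taylor remainder $R_P(z)=A(z)-A(P)-DA(P)(z-P)$ satisfies
\begin{equation}\label{eq:rem}
|R_P(z)|^{p'}\lesssim N_P(z-P).
\end{equation}
Indeed, if $0<|z-P|\le\frac12(\kappa+|P|)$, then $|R_P(z)|\lesssim(\kappa+|P|)^{p-3}|z-P|^2$, and we use $2p'\ge2$. Otherwise $|R_P(z)|\lesssim|z-P|^{p-1}$.

The \emph{excess} of $v$ on $U$ is $\cE(v;U)=\|V(Ev)-(V(Ev))_U\|_{2,U}$. The \emph{mean strain} is $P=V^{-1}((V(Ev))_U)$. By \eqref{eq:V} and \eqref{eq:VA},
\begin{equation}\label{eq:exc}
\cE(v;U)^2\approx\fint_UN_P(Ev-P),\qquad \cE(v;U)^{2/p'}\lesssim\inf_{c\in\Sym}\|A(Ev)-c\|_{p',U}.
\end{equation}

\subsection{Function spaces}
Let $D$ be a model domain of radius $r$ and $1<m<\infty$. We use the Bogovski\u\i\ operator on $D$, which is bounded from mean-free $L^m$ to $W_0^{1,m}$ for all such $m$, and Korn's inequality $\|\nabla w-(\nabla w)_D\|_{m,D}\lesssim\|Ew-P\|_{m,D}$, valid for every $P\in\Sym$ (see \cite{DRS}). If $D$ is a half-cube and $w$ is divergence-free and vanishes on $\{x_n=0\}$, then
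\begin{equation}\label{eq:korn}
\|\nabla w-b\otimes\en\|_{m,D}\lesssim\|Ew-P\|_{m,D},\quad b=(\partial_nw')_D\in\R^{n-1},\qquad
r^{-1}\|w\|_{m,D}+\|\nabla w\|_{m,D}\lesssim\|Ew\|_{m,D}.
\end{equation}
The second inequality is classical. For the first, Korn's and Poincar\'e's inequalities give an affine approximation of $w$ with gradient $(\nabla w)_D$. By the trace inequality its tangential derivatives are bounded by $\|Ew-P\|_{m,D}$, and so is $(\partial_nw_n)_D$ because $\dv w=0$. Taking $m=2$ and $m=p$, we obtain all these inequalities for the modular $\fint N_P(\cdot)$ as well, uniformly in $P$.

For a function $g$, let $\beta_g(x,r)=r^{-1}\inf_{\ell\text{ affine}}\|g-\ell\|_{p',B_r(x)}$. Since $1<q<2$ and $p'<nq/(n-q)$, Dorronsoro's theorem (\cite{Do}, \cite[Section~3.5]{Tr}) states that $g\in L^q(\R^n)\cap L^{p'}(\R^n)$ lies in $W^{1,q}(\R^n)$ exactly when the right-hand side below is finite, and that
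\begin{equation}\label{eq:dor}
\|g\|_{W^{1,q}(\R^n)}\approx\|g\|_{L^q(\R^n)}+\Big\|\Big(\int_0^1\beta_g(\cdot,r)^2\,\frac{dr}r\Big)^{1/2}\Big\|_{L^q(\R^n)} .
\end{equation}

\subsection{Solutions on model domains}
We call $v\in\cW(D)$ a \emph{solution with datum} $H\in L^{p'}(D,\R^{n\times n})$ if
\begin{equation}\label{eq:model}
\int_DA(Ev):E\varphi=\int_DH:\nabla\varphi\qquad\text{for all }\varphi\in\cW_0(D).
\end{equation}
It is \emph{homogeneous} if $H=0$. Adding an affine function to $H$ does not change \eqref{eq:model}, because fields in $\cW_0(D)$ have mean zero. The rescaling $v\mapsto v(r\,\cdot)/r$ leaves $A$ unchanged, and rotations preserve Assumption~(A).

We also need the classical $L^{p'}$ and Schauder theory of Stokes systems with constant coefficients \cite{ADN,GM,DoK}, in the following form. Let $M$ be a linear map of $\Sym$ with $M\xi:\xi\ge L^{-1}|\xi|^2$ and $|M|\le L$. Let $w\in\cW(D)$ solve \eqref{eq:model} with $M$ in place of $A$. Then $w=w_0+w_1$ on $\frac34D$, where both terms are divergence-free and, on a half-cube, vanish on $\{x_n=0\}$; the field $w_0$ solves the homogeneous linear system; and
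\begin{equation}\label{eq:lin1}
\|\nabla w_1\|_{p',\frac34D}\lesssim\|H\|_{p',D}.
\end{equation}
Every such homogeneous solution $w_0\in W^{1,p'}(\frac34D)$ satisfies
\begin{equation}\label{eq:lin2}
\sup_{\frac12D}\big(r|\nabla^2w_0|+r^2|\nabla^3w_0|\big)\lesssim\|\nabla w_0\|_{p',\frac34D}.
\end{equation}
Here $w_1$ solves the Dirichlet problem on a smooth domain between $\frac34D$ and $D$. To apply results stated for coefficients that are elliptic on all matrices, subtract $(2L)^{-1}\nabla w:(\nabla\varphi)^T$ from the bilinear form. This term integrates to zero.

\section{Comparison results}\label{sec:comp}
In this section $D$ is a model domain of radius $r$ and $v$ is a solution with datum $H$. We write $\cE=\cE(v;D)$ and denote by $P$ the mean strain on $D$.

\subsection{Nonlinear approximation}
\begin{prop}\label{prop:comp}
The homogeneous solution $h\in v+\cW_0(D)$ satisfies $\cE(h;D)\lesssim\cE$ and
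\[
\|V(Ev)-V(Eh)\|_{2,D}^{2/p'}\lesssim\min\big\{\cE^{2/p'},\|H\|_{p',D}\big\}.
\]
\end{prop}
\begin{proof}
Testing the system for $h$ with $h-v$ gives
\[
\int_D(A(Eh)-A(P)):(Eh-P)=\int_D(A(Eh)-A(P)):(Ev-P).
\]
By \eqref{eq:V} and \eqref{eq:young}, $\|V(Eh)-V(P)\|_{2,D}\lesssim\cE$. This proves both bounds involving $\cE$. Let $d=\|V(Ev)-V(Eh)\|_{2,D}$. Testing both systems with $v-h$ and using Korn's inequality, we find $d^2\lesssim\|H\|_{p',D}\|E(v-h)\|_{p,D}\lesssim\|H\|_{p',D}\,d^{2/p}$.
\end{proof}

\subsection{Linearization}
\begin{prop}\label{prop:lin}
Let $\Lambda=\|H\|_{p',D}+\cE^{2/p'}$. There is a smooth field $Z$ on $\frac12D$ with $\|A(Ev)-Z\|_{p',\frac12D}\lesssim\Lambda$ and
\begin{align*}
r^2\sup_{\frac12D}|\nabla^2Z|&\lesssim\inf_{\ell\text{ affine}}\|A(Ev)-\ell\|_{p',D}+\Lambda&&\text{if $D$ is a ball},\\
r\sup_{\frac12D}|\nabla Z|&\lesssim\inf_{c\in\Sym}\|A(Ev)-c\|_{p',D}+\Lambda&&\text{if $D$ is a half-cube}.
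\end{align*}
\end{prop}
\begin{proof}
By \eqref{eq:rem} and \eqref{eq:exc}, $R=R_P(Ev)$ satisfies $\|R\|_{p',D}\lesssim\cE^{2/p'}$. If $\kappa+|P|=0$, then $A(Ev)=R$ and we take $Z=0$. Otherwise put $\lambda=(\kappa+|P|)^{p-2}$, $M=\lambda^{-1}DA(P)$ and $w=\lambda v$. Then
\[
A(Ev)=c_0+MEw+R,\qquad c_0=A(P)-DA(P)P ,
\]
so $w$ solves the linear system with datum $H-R$. Split $w=w_0+w_1$ as above and let $Z=c_0+MEw_0$. By \eqref{eq:lin1}, $\|A(Ev)-Z\|_{p',\frac34D}\lesssim\Lambda$.

Let $D$ be a ball and $\ell$ an affine $\Sym$-valued function. The trace-free part of $M^{-1}(\ell-c_0)$ is affine, so it equals $EY$ for a divergence-free polynomial field $Y$ of degree at most two. Since $Ew_0$ is trace-free, $\|E(w_0-Y)\|_{p',\frac34D}\lesssim\|Z-\ell\|_{p',\frac34D}$. After adding a rigid motion to $Y$, the same bound holds for $\nabla(w_0-Y)$. The field $MEY$ is affine, so $Y$ solves the homogeneous linear system. We apply \eqref{eq:lin2} to $w_0-Y$.

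If $D$ is a half-cube and $c\in\Sym$, then \eqref{eq:korn} gives $b\in\R^{n-1}$ with $\|\nabla(w_0-bx_n)\|_{p',\frac34D}\lesssim\|Z-c\|_{p',\frac34D}$. We apply \eqref{eq:lin2} to $w_0-bx_n$.
\end{proof}

\section{Excess decay}\label{sec:decay}

\subsection{Homogeneous solutions}
The aim of this subsection is the following averaged decay estimate.

\begin{prop}\label{prop:hom}
Let $h$ be a homogeneous solution in a model domain $D$ of radius $r$ centred at $0$, and let $0<\sigma\le1/8$. Then
\begin{align}
\fint_{B_{r/4}}\cE(h;B_{\sigma r}(x))^s\,dx&\lesssim\sigma^{q+\eta}\cE(h;D)^s&&\text{if $D$ is a ball},\label{eq:homint}\\
\sigma\fint_{(-r/8,r/8)^{n-1}}\cE(h;Q^+_{\sigma r}(x'))^s\,dx'&\lesssim\sigma^{q+\eta}\cE(h;D)^s&&\text{if $D$ is a half-cube}.\label{eq:hombd}
\end{align}
\end{prop}

The first lemma is the usual difference quotient estimate; for balls compare \cite{DK}.

\begin{lem}\label{lem:tan}
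Let $r=1$ and $\cE=\cE(h;D)$. Then $\|\nabla V(Eh)\|_{L^2(\frac12D)}\lesssim\cE$ if $D$ is a ball, and $\|\nabla'V(Eh)\|_{L^2(\frac12D)}\lesssim\cE$ if $D$ is a half-cube.
\end{lem}
\begin{proof}
Let $P$ be the mean strain. Put $w=h-(\nabla h)_Dx$ on a ball, and $w=h-bx_n$ with $b$ from \eqref{eq:korn} on a half-cube. Then $\int_DN_P(\nabla w)\lesssim\cE^2$. Let $0<|k|\le1/8$, with $k$ tangential in the second case, and let $\frac12\le\rho<\rho'\le\frac34$. Choose a cutoff $0\le\zeta\le1$ equal to $1$ on $\rho D$, vanishing in $D\setminus\rho'D$, with $|\nabla\zeta|\lesssim(\rho'-\rho)^{-1}$. Let $\psi$ be the Bogovski\u\i\ solution of $\dv\psi=\nabla\zeta\cdot\Delta_kw$ in $\rho'D$. Then $\zeta\Delta_kw-\psi\in\cW_0(\rho'D)$. We test the systems for $h$ and $h(\cdot+k)$ with this field and get
\[
\int_{\rho D}|\Delta_kV(Eh)|^2\lesssim\frac{|k|}{\rho'-\rho}\int_{\rho'D}|\Delta_kA(Eh)|\,g,\qquad g=\frac{\rho'-\rho}{|k|}\big(|\nabla\zeta||\Delta_kw|+|\nabla\psi|\big).
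\]
Since $\int_{\rho'D}N_P(g)\lesssim\cE^2$, \eqref{eq:CS} and Young's inequality give
\[
\int_{\rho D}|\Delta_kV(Eh)|^2\le\frac12\int_{\rho'D}|\Delta_kV(Eh)|^2+\frac{C|k|^2\cE^2}{(\rho'-\rho)^2}.
\]
The iteration lemma \cite[Lemma~6.1]{Gi} completes the proof.
\end{proof}

The next lemma replaces an estimate of normal derivatives.

\begin{lem}[Approximation by Poiseuille flows]\label{lem:poi}
Let $h$ be a homogeneous solution in $Q_4^+=Q_4^+(0)$. Put $\cE=\cE(h;Q_4^+)$ and $T=\|\nabla'V(Eh)\|_{L^2(Q_4^+)}$. Then, for $0<\theta<1$,
\[
\cE(h;Q_\theta^+)^2\le C\theta^{p'}\cE^2+C_\theta T^2 .
\]
\end{lem}
\begin{proof}
Call a quantity \emph{negligible} if it is at most $\ve\cE^2+C_\ve T^2$ for every $\ve>0$. By \eqref{eq:korn} and \eqref{eq:V}, there is $b_*\in\R^{n-1}$ such that $P=b_*\odot\en$ satisfies $\|V(Eh)-V(P)\|_{2,Q_4^+}\lesssim\cE$. Write $N=N_P$. The second inequality in \eqref{eq:korn} then gives $\int_{Q_4^+}N(\nabla h-b_*\otimes\en)\lesssim\cE^2$. Define
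\[
b(x_n)=\fint_{(-1,1)^{n-1}}\partial_nh'(y',x_n)\,dy' .
\]
By Jensen's inequality, $\int_0^1N(b-b_*)\lesssim\cE^2$.

\smallskip\noindent\textbf{Step 1. $h$ is close to a shear flow.}
For $k\in[-2,2]^{n-1}$ we have $\|\Delta_kV(Eh)\|_{L^2(Q_1^+)}\lesssim T$. By \eqref{eq:shift}, $\int_{Q_1^+}N(E\Delta_kh)$ is negligible, uniformly in $k$. The field $\Delta_kh$ vanishes on the wall, so by \eqref{eq:korn} the same is true of $\int_{Q_1^+}N(\Delta_kh)+N(\nabla\Delta_kh)$.

The difference $b-\partial_nh'$ is an average of the functions $\Delta_k\partial_nh'$, with bounded density in $k$. If $\chi\in C_c^\infty((-1,1)^{n-1})$ and $\int\chi=1$, then for $i<n$
\[
\partial_ih=-\int\Delta_k\partial_ih\ \chi(k)\,dk-\int\Delta_kh\ \partial_i\chi(k)\,dk .
\]
Finally, $\partial_nh_n=-\sum_{i<n}\partial_ih_i$. Thus $\int_{Q_1^+}N(\nabla h-b\otimes\en)$ is negligible. Put $V_1(b)=V(b\odot\en)$. By \eqref{eq:shift},
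\[
W_1^2=\int_{Q_1^+}|V(Eh)-V_1(b)|^2\quad\text{is negligible.}
\]

\smallskip\noindent\textbf{Step 2. The shear flow is close to a Poiseuille flow.}
For $a\in\R^{n-1}$, let $\fs(a)$ be the tangential part of $A(a\odot\en)\en$. Since
\[
(\fs(a)-\fs(\tilde a))\cdot(a-\tilde a)=\big(A(a\odot\en)-A(\tilde a\odot\en)\big):\big((a-\tilde a)\odot\en\big),
\]
the pair $(\fs,V_1)$ satisfies \eqref{eq:V}--\eqref{eq:young} in place of $(A,V)$. We apply the Browder--Minty theorem on the affine subspace of $L^p((0,1),\R^{n-1})$ defined by two moment conditions. It yields $b_0$ and $c_0,c_1\in\R^{n-1}$ with
\[
\int_0^1(b-b_0)\,dy=\int_0^1y\,(b-b_0)\,dy=0,\qquad \fs(b_0(y))=c_0+c_1y .
\]
In particular $\int_0^1(\fs(b_0)-\fs(b_*))\cdot(b_0-b)=0$. By \eqref{eq:young}, $\int_0^1N(b_0-b_*)\lesssim\int_0^1N(b-b_*)\lesssim\cE^2$.

Put $\psi_1(y)=\int_0^y(b-b_0)$ and $\psi_2(y)=\int_0^y\psi_1$. Both functions vanish at $0$ and at $1$. Hence
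\[
\varphi(x)=\big(\chi(x')\psi_1(x_n),\,-\nabla\chi(x')\cdot\psi_2(x_n)\big)
\]
belongs to $\cW_0(Q_1^+)$, and $\int_{Q_1^+}N(\nabla\varphi)\lesssim\cE^2$. The field $A(b\odot\en)$ depends only on $x_n$, and derivatives of $\chi$ have integral zero. Using also the moment conditions and the system for $h$, we obtain
\[
\int_0^1(\fs(b)-\fs(b_0))\cdot(b-b_0)=\int_{Q_1^+}A(b\odot\en):\nabla\varphi=\int_{Q_1^+}\big(A(b\odot\en)-A(Eh)\big):\nabla\varphi .
\]
By \eqref{eq:V} and \eqref{eq:CS}, $W_2^2=\int_0^1|V_1(b)-V_1(b_0)|^2\lesssim W_1\cE$. So $W_2^2$ is negligible.

\smallskip\noindent\textbf{Step 3. Decay for the Poiseuille flow.}
If $c_1=0$, then $b_0$ is constant. Otherwise let $K=(\kappa^{p-1}+|c_0|+|c_1|)^{p'-2}|c_1|^2$. As $p'<2$, \eqref{eq:VA} gives
\[
K\lesssim\int_0^1\!\!\int_0^1|V_1(b_0(y))-V_1(b_0(\tilde y))|^2\,dy\,d\tilde y\lesssim\cE^2
\]
and, for $0<y<1$,
\[
|V_1(b_0(y))-V_1(b_0(0))|^2\approx(\kappa^{p-1}+|c_0|+|c_1|y)^{p'-2}|c_1|^2y^2\le Ky^{p'} .
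\]
In both cases $\cE(h;Q_\theta^+)^2\lesssim\theta^{p'}\cE^2+\theta^{-n}(W_1^2+W_2^2)$. We conclude by choosing $\ve=\theta^{n+p'}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hom}]
We may take $r=1$. Write $\cE=\cE(h;D)$.

Let $D$ be a ball. By Lemma~\ref{lem:tan} and Poincar\'e's inequality, the function $x\mapsto\cE(h;B_{\sigma}(x))^2$ on $B_{1/4}$ has average $\lesssim\sigma^2\cE^2$ and supremum $\lesssim\sigma^{2-n}\cE^2$. So the left-hand side of \eqref{eq:homint} is $\lesssim\sigma^s\cE^s$ if $s\le2$, and $\lesssim\sigma^{n-(n-2)s/2}\cE^s$ if $s\ge2$. Both exponents are at least $q+\eta$.

Let $D$ be a half-cube, and for $\rho\le1/4$ put
\[
Y(\rho)=\rho\int_{(-1/4,1/4)^{n-1}}\cE(h;Q_\rho^+(x'))^2\,dx' .
\]
We apply Lemma~\ref{lem:poi}, rescaled, in each $Q_\rho^+(x')$, integrate in $x'$ and use Lemma~\ref{lem:tan}. For $\theta<1/4$ this gives
\[
Y(\theta\rho)\le C\theta^{1+p'}Y(\rho)+C_\theta\rho^2\cE^2 .
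\]
Since $1+p'>2$, we can fix $\theta$ with $C\theta^{1+p'}\le\theta^2/2$. Iteration yields $Y(\rho)\lesssim\rho^2\cE^2$ for all $\rho\le1/4$. For $x'\in(-1/8,1/8)^{n-1}$ we have $Q_\sigma^+(x')\subset Q_{2\sigma}^+(y')$ whenever $|y'-x'|<\sigma$. Hence
\[
\cE(h;Q_\sigma^+(x'))^2\lesssim\sigma^{-n}Y(2\sigma)\lesssim\sigma^{2-n}\cE^2 .
\]
So the left-hand side of \eqref{eq:hombd} is $\lesssim\sigma^{1+s/2}\cE^s$ if $s\le2$, and $\lesssim\sigma^{n-(n-2)s/2}\cE^s$ if $s\ge2$. Again both exponents are at least $q+\eta$.
\end{proof}

\subsection{Interior estimate}
\begin{prop}\label{prop:int}
Let $u\in\cW(B_R)$ be a weak solution of $-\dv A(Eu)+\nabla\pi=f\in L^q(B_R)$. Then $S=A(Eu)\in W^{1,q}(B_{R/2})$ and
\[
\|\nabla S\|_{q,B_{R/2}}\lesssim\|f\|_{q,B_R}+R^{-1}\inf_{c\in\Sym}\|S-c\|_{p',B_R}.
\]
\end{prop}
\begin{proof}
We may take $R=1$. We may also assume $f\in C_c^\infty(B_1)$. Indeed, if $f_k\to f$ in $L^q$, the solutions $u_k\in u+\cW_0(B_1)$ with forces $f_k$ satisfy $\|E(u_k-u)\|_{L^p}^{p-1}\lesssim\|f_k-f\|_{L^q}$, so that $A(Eu_k)\to S$ in $L^{p'}$.

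Cutting off the gradient of the Newtonian potential of $f$, we obtain $F\in C_c^\infty(\R^n)$ with $-\dv F=f$ in $B_1$ and $\|F\|_{W^{1,q}}\lesssim\|f\|_{L^q}$. Let $c$ attain the infimum in the statement, and put $\Theta=\|S-c\|_{p',B_1}$.

Fix $\frac12\le\rho<\rho'<1$, and let $\sigma\le1/8$ be chosen below. Set $r_0=(\rho'-\rho)/4$, $r_j=\sigma^jr_0$ and $U_j=B_{\rho+2r_0+r_j}$. For $x\in U_j$ we have $B_{r_j}(x)\subset B_{\rho'}$, and we define
\[
\omega_j(x)=r_j^{-1}\cE(u;B_{r_j}(x))^{2/p'},\qquad \beta_j(x)=\beta_S(x,r_j),\qquad \delta_j(x)=\beta_F(x,r_j).
\]
On $B_{r_j}(x)$ the field $u$ is a solution with a datum $H=F-\ell$, where $\ell$ is affine and $\|H\|_{p',B_{r_j}(x)}=r_j\delta_j(x)$. Below, $\nu$ denotes positive exponents depending only on $n$. By \eqref{eq:exc}, $\omega_0+\beta_0\lesssim r_0^{-\nu}\Theta$.

\smallskip\noindent\textbf{Step 1. Two recursions.}
Proposition~\ref{prop:comp} and \eqref{eq:homint} give, for $z\in U_j$,
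\[
\fint_{B_{r_j/4}(z)}\omega_{j+1}^q\le C\sigma^\eta\omega_j(z)^q+C_\sigma\min\{\omega_j(z),\delta_j(z)\}^q ,
\]
where $\omega_{j+1}$ is defined on $B_{r_j/4}(z)$ by the same formula. If $x\in U_{j+1}$, then $B_{r_j/4}(x)\subset U_j$. Integrating in $z$ we find
\[
\int_{U_{j+1}}\omega_{j+1}^q\le C\sigma^\eta\int_{U_j}\omega_j^q+C_\sigma\int_{U_j}\min\{\omega_j,\delta_j\}^q .
\]
Proposition~\ref{prop:lin} and Taylor's formula for $Z$ give, pointwise in $U_{j+1}$,
\[
\beta_{j+1}\le C\sigma\beta_j+C_\sigma(\omega_j+\delta_j).
\]
Fix $\sigma$ so that $C\sigma^\eta\le1/2$ in both inequalities. Let $\mathcal B=(\sum_j\beta_j^2)^{1/2}$ on $U=B_{\rho+2r_0}$. We sum the recursions, use $\ell^q\subset\ell^2$ for $(\omega_j)$, and apply \eqref{eq:dor} to $F$. The result is
\begin{equation}\label{eq:B}
\|\mathcal B\|_{L^q(U)}\lesssim r_0^{-\nu}\Theta+\|f\|_{L^q}+I^{1/q},\qquad I=\sum_j\int_{U_j}\min\{\omega_j,\delta_j\}^q .
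\end{equation}

\smallskip\noindent\textbf{Step 2. Differentiability of $S$.}
Let $\ell_j$ be a best affine approximation of $S-c$ on $B_{r_j}(x)$, where $x\in U$. Comparing consecutive scales, we get
\[
|\nabla\ell_j|+r_0^{-1}|\ell_j(x)|\lesssim r_0^{-\nu}\Theta+\sum_{i\le j}\beta_i(x),\qquad |S(x)-c|\lesssim r_0^{-\nu}\Theta+\mathcal B(x),
\]
the second inequality at Lebesgue points. Let $\zeta\in C_c^\infty(B_{\rho+r_0})$ equal $1$ on $B_\rho$, with $|\nabla^i\zeta|\lesssim r_0^{-i}$ for $i\le2$. Put $g=\zeta(S-c)$. Approximating $g$ by the first-order Taylor polynomial of $\zeta\ell_j$, we obtain
\[
\beta_g(x,r_j)\lesssim\beta_j(x)+\sigma^j\big(r_0^{-\nu}\Theta+\sqrt{j+1}\,\mathcal B(x)\big).
\]
For $r\le r_0$ the function $\beta_g(\cdot,r)$ vanishes outside $U$, and for $r\in[r_0,1]$ it is $\lesssim r_0^{-\nu}\Theta$. Hence \eqref{eq:dor} and \eqref{eq:B} imply
\begin{equation}\label{eq:pre}
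\|\nabla S\|_{L^q(B_\rho)}\lesssim(\rho'-\rho)^{-\nu}\Theta+\|f\|_{L^q}+I^{1/q}.
\end{equation}
Since $F$ is smooth, $\delta_j\le C_Fr_j$, and $I$ is finite. Thus $S\in W^{1,q}_{\rm loc}(B_1)$.

\smallskip\noindent\textbf{Step 3. The estimate of $I$.}
Let $G=(\mathcal M|\nabla F|^t)^{1/t}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Then $\|G\|_{L^q}\lesssim\|f\|_{L^q}$. By the Sobolev--Poincar\'e inequality, $\delta_j(x)\lesssim G(y)$ for all $y\in B_{r_j}(x)$.

Put $l=2t/p'$, which exceeds $1$. Since $t>np'/(n+p')$, we can choose $\vartheta>0$ with $n(1/l-1/2)<\vartheta<p'/2$. Then $W^{\vartheta,l}$ embeds into $L^2$ on balls, and $t-\vartheta l>0$. The fractional Sobolev--Poincar\'e inequality gives
\[
\omega_j(x)^t\lesssim r_j^{-n}\iint_{B_{r_j}(x)\times B_{r_j}(x)}\Big(\frac{|y-\tilde y|}{r_j}\Big)^{t-\vartheta l}\,\frac{|V(Eu(y))-V(Eu(\tilde y))|^l}{|y-\tilde y|^{n+t}}\,dy\,d\tilde y .
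\]
We multiply by $\delta_j(x)^{q-t}$, integrate in $x$, and sum over the indices $j$ with $2r_j\ge|y-\tilde y|$. With Lemma~\ref{lem:sup} this yields
\[
I\lesssim\iint_{B_{\rho'}\times B_{\rho'}}\frac{|V(Eu(y))-V(Eu(\tilde y))|^l}{|y-\tilde y|^{n+t}}\min\{G(y),G(\tilde y)\}^{q-t}\,dy\,d\tilde y\lesssim\|\nabla S\|_{L^q(B_{\rho'})}^t\|f\|_{L^q}^{q-t}.
\]
By \eqref{eq:pre} and Young's inequality,
\[
\|\nabla S\|_{L^q(B_\rho)}\le\tfrac12\|\nabla S\|_{L^q(B_{\rho'})}+C(\rho'-\rho)^{-\nu}\Theta+C\|f\|_{L^q}.
\]
The claim follows from \cite[Lemma~6.1]{Gi}, applied on the interval $[\frac12,\frac34]$.
\end{proof}

\subsection{Boundary estimate}
Let $u$ solve \eqref{eq:main} and $S=A(Eu)$. Testing with $u$ gives
\begin{equation}\label{eq:energy}
\|S\|_{L^{p'}(\Omega)}+\big\|\kappa+|\nabla u|\big\|_{L^p(\Omega)}^{p-1}\lesssim\Gamma:=\|f\|_{L^q(\Omega)}+\kappa^{p-1}.
\end{equation}
For $z\in\partial\Omega$ and $\Omega_r=\Omega\cap B_r(z)$, we define
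\begin{gather*}
\alpha(z,r)=r^{-1}\inf_{c\in\Sym}\|S-c\|_{p',\Omega_r},\qquad \omega(z,r)=r^{-1}\cE(u;\Omega_r)^{2/p'},\\
\mu(z,r)=\big\|\kappa+|\nabla u|\big\|_{p,\Omega_r}^{p-1},\qquad \gamma(z,r)=\|f\|_{t,\Omega_r}.
\end{gather*}

\begin{prop}\label{prop:bd}
There are $\sigma\in(0,1)$ and $r_0>0$, depending only on $n,p,q,L,\Omega$, such that with $r_j=\sigma^jr_0$
\[
\sum_{j\ge0}r_j\int_{\partial\Omega}\alpha(z,r_j)^q\,d\cH(z)\lesssim\Gamma^q .
\]
\end{prop}
\begin{proof}
\textbf{Step 1. Flattening.}
Fix $z\in\partial\Omega$ and $r$ below a threshold depending on $\Omega$. Write $\alpha,\omega,\mu,\gamma$ for the values at $(z,r)$. After a rigid motion, $z=0$ and $\Omega$ is locally $\{x_n>g(x')\}$, with $g(0)=0$, $\nabla g(0)=0$ and $|\nabla^2g|\lesssim1$. Let $\Phi(y)=(y',y_n+g(y'))$. Take $c_1=c_1(n)$ so small that $D=Q_{c_1r}^+(0)$ satisfies $\Phi(D)\subset\Omega_r$.

Since $\det\nabla\Phi=1$, the Piola transform $\varphi\mapsto\tilde\varphi=(\nabla\Phi\,\varphi)\circ\Phi^{-1}$ and its inverse preserve divergence-free fields. On $D$ we have $|\nabla\tilde\varphi\circ\Phi-\nabla\varphi|\lesssim r|\nabla\varphi|+|\varphi|$. Poincar\'e's inequality therefore gives
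\begin{equation}\label{eq:piola}
\|\nabla\tilde\varphi\circ\Phi-\nabla\varphi\|_{p,D}\lesssim r\|\nabla\varphi\|_{p,D}\qquad\text{for }\varphi\in\cW(D).
\end{equation}
Define $v\in\cW(D)$ by $\tilde v=u$. For small $r$, \eqref{eq:piola} gives $\|\nabla v\|_{p,D}^{p-1}\lesssim\mu$. By \eqref{eq:A}, H\"older's inequality and \eqref{eq:VA},
\begin{equation}\label{eq:flat}
\|V(Ev)-V(Eu)\circ\Phi\|_{2,D}^{2/p'}\lesssim\|A(Ev)-S\circ\Phi\|_{p',D}\lesssim r\mu .
\end{equation}
For $\varphi\in\cW_0(D)$ we test \eqref{eq:main} with $\tilde\varphi$. Using \eqref{eq:piola}, \eqref{eq:flat} and the embedding $W_0^{1,p}\subset L^{t'}$, we get
\[
\Big|\fint_DA(Ev):E\varphi\Big|\lesssim r(\mu+\gamma)\|\nabla\varphi\|_{p,D}.
\]
By the Hahn--Banach theorem, $v$ is a solution with a datum $H$ such that $\|H\|_{p',D}\lesssim r(\mu+\gamma)$. Moreover, by \eqref{eq:flat},
\[
\cE(v;D)^{2/p'}\lesssim r(\omega+\mu),\qquad \inf_{c\in\Sym}\|A(Ev)-c\|_{p',D}\lesssim r(\alpha+\mu).
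\]

\smallskip\noindent\textbf{Step 2. One step of the iteration.}
Let $\Sigma=\partial\Omega\cap B_{c_1r/8}(z)$ and $\sigma\le c_1/16$. For $x\in\Sigma$, the set $\Phi^{-1}(\Omega\cap B_{\sigma r}(x))$ lies in $Q^+_{2\sigma r}(x')\subset\frac12D$ and has comparable measure. Proposition~\ref{prop:comp}, \eqref{eq:hombd} and \eqref{eq:flat} give
\begin{equation}\label{eq:B1}
\sigma\fint_\Sigma\omega(x,\sigma r)^q\,d\cH(x)\le C\sigma^\eta\omega^q+C_\sigma(\mu+\gamma)^q .
\end{equation}
Proposition~\ref{prop:lin} and \eqref{eq:flat} give, for $x\in\Sigma$,
\begin{equation}\label{eq:B2}
\alpha(x,\sigma r)\le C\alpha+C_\sigma(\omega+\mu+\gamma).
\end{equation}
By \eqref{eq:korn} and \eqref{eq:exc}, the vector $b=(\partial_nv')_D$ satisfies $|b|^{p-1}\lesssim\mu$ and $\|\nabla v-b\otimes\en\|_{p,D}^{p-1}\lesssim r(\omega+\mu)$. Together with \eqref{eq:piola}, this shows that for $x\in\Sigma$
\begin{equation}\label{eq:B3}
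\mu(x,\sigma r)\le C\mu+C_\sigma r(\omega+\mu).
\end{equation}

\smallskip\noindent\textbf{Step 3. Summation.}
Let $\mathsf A_j,\mathsf W_j,\mathsf M_j,\mathsf G_j$ be the quantities $r_j\int_{\partial\Omega}\phi(z,r_j)^q\,d\cH$ for $\phi=\alpha,\omega,\mu,\gamma$, respectively. We raise \eqref{eq:B2} and \eqref{eq:B3} to the power $q$ and average them over $\Sigma$. Then we integrate all three inequalities in $z$. The weight $r_{j+1}=\sigma r_j$ supplies a factor $\sigma$, and we obtain
\begin{align*}
\mathsf W_{j+1}&\le C\sigma^\eta\mathsf W_j+C_\sigma(\mathsf M_j+\mathsf G_j),\\
\mathsf A_{j+1}&\le C\sigma\mathsf A_j+C_\sigma(\mathsf W_j+\mathsf M_j+\mathsf G_j),\\
\mathsf M_{j+1}&\le C\sigma\mathsf M_j+C_\sigma r_0^q(\mathsf W_j+\mathsf M_j).
\end{align*}
Fix $\sigma$ with $C\sigma^\eta\le1/2$ and sum over $j\le J$. We insert the first inequality into the third and fix $r_0$ small enough to absorb the terms containing $r_0^q$. This gives, uniformly in $J$,
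\[
\sum_{j\le J}(\mathsf A_j+\mathsf W_j+\mathsf M_j)\lesssim\mathsf A_0+\mathsf W_0+\mathsf M_0+\sum_j\mathsf G_j .
\]
The terms with index $0$ are $\lesssim\Gamma^q$ by \eqref{eq:energy}.

Finally, let $G=(\mathcal M(|f|^t1_\Omega))^{1/t}$ and $d=\operatorname{dist}(\cdot,\partial\Omega)$. Then $\gamma(z,r_j)\lesssim G$ on $B_{r_j}(z)$. This ball meets the layer $L_j=\Omega\cap\{r_j/4<d<r_j\}$ in a set of measure $\approx r_j^n$. By Fubini's theorem, $\mathsf G_j\lesssim\int_{L_j}G^q$. The layers are disjoint and $t<q$, so $\sum_j\mathsf G_j\lesssim\|f\|_{L^q(\Omega)}^q$.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let $d=\operatorname{dist}(\cdot,\partial\Omega)$ and $a(x)=d(x)^{-1}\inf_c\|S-c\|_{p',B_{d(x)/2}(x)}$. We apply Proposition~\ref{prop:int} in each ball $B_{d(x)/2}(x)$, raise to the power $q$ and integrate over $x\in\Omega$. By Fubini's theorem,
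\[
\int_\Omega|\nabla S|^q\lesssim\int_\Omega|f|^q+\int_\Omega a^q .
\]
Let $r_j$ be as in Proposition~\ref{prop:bd}. Where $d\ge r_0/4$, we have $a\lesssim\Gamma$ by \eqref{eq:energy}. Suppose that $r_{j+1}/4\le d(x)<r_j/4$. Then $\partial\Omega\cap B_{r_j/2}(x)$ has measure $\approx r_j^{n-1}$. For each $z$ in this set, $B_{d(x)/2}(x)\subset\Omega\cap B_{r_j}(z)$, and so $a(x)\lesssim\alpha(z,r_j)$. Averaging in $z$ and integrating in $x$, we get
\[
\int_{\{r_{j+1}/4\le d<r_j/4\}}a^q\lesssim r_j\int_{\partial\Omega}\alpha(z,r_j)^q\,d\cH(z).
\]
Proposition~\ref{prop:bd} now gives $\|\nabla S\|_{L^q(\Omega)}\lesssim\Gamma$. Since $\nabla\pi=f+\dv S$, the same bound holds for $\nabla\pi$. Poincar\'e's inequality and \eqref{eq:energy} control the full norms.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) If $n=2$, then $u$ is bounded and $u\cdot\nabla u\in L^2$, so Theorem~\ref{thm} applies directly. If $n=3$, then $u\cdot\nabla u\in L^{3/2}$, which settles the case $q\le3/2$. For $q>3/2$, the theorem with exponent $3/2$ gives $S\in L^3$. By Korn's inequality, $\nabla u\in L^{3(p-1)}$. Thus $u$ is bounded and $u\cdot\nabla u\in L^2$, and we apply the theorem again.

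(ii) Since $W^{1,12/5}\subset L^{12}$, we have $u\cdot\nabla u\in L^\infty(0,T;L^2(\Omega))$. At almost every time, $u$ solves \eqref{eq:main} with the force $f-\partial_tu-u\cdot\nabla u$. We square the estimate of Theorem~\ref{thm} and integrate in time.
\end{proof}

\appendix
\section{A weighted superposition estimate}
Mironescu \cite{Mi} showed that a power of order $\vartheta\in(0,1)$ maps $W^{1,t}$ into $W^{\vartheta,t/\vartheta}$. We need the following weighted, vector-valued version. It does not use the equation.

\begin{lem}\label{lem:sup}
Let $B$ be a ball, $1<t<q$ and $l=2t/p'$. Let $z:B\to\Sym$ be such that $S=A(z)\in W^{1,q}(B)$, and let $0\le G\in L^q(B)$. Then
\[
\iint_{B\times B}\frac{|V(z(y))-V(z(\tilde y))|^l}{|y-\tilde y|^{n+t}}\min\{G(y),G(\tilde y)\}^{q-t}\,dy\,d\tilde y\lesssim\|\nabla S\|_{L^q(B)}^t\|G\|_{L^q(B)}^{q-t}.
\]
\end{lem}
\begin{proof}
By symmetry we may restrict the integral to $|S(\tilde y)|\le|S(y)|$. Put $b=\kappa^{p-1}+|S(y)|$. We may assume $b>0$, since otherwise the integrand vanishes. As $p'<2$, we have $l>t$, and we fix $m$ with $t<m<\min\{l,q\}$. Using \eqref{eq:VA} and $|S(y)-S(\tilde y)|\le2b$, we get
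\[
|V(z(y))-V(z(\tilde y))|^l\lesssim b^{t-l}|S(y)-S(\tilde y)|^l\lesssim b^t\min\big\{1,\,b^{-m}|S(y)-S(\tilde y)|^m\big\}.
\]
Let $K=(\mathcal M(|\nabla S|^m1_B))^{1/m}$. Integrating $\nabla S$ along segments shows that, for almost every $y\in B$ and all $\rho>0$,
\[
\rho^{-n}\int_{B\cap B_\rho(y)}|S(y)-S(\tilde y)|^m\,d\tilde y\lesssim\rho^mK(y)^m .
\]
Splitting into dyadic annuli, we find that the integral in $\tilde y$ is at most a constant times
\[
G(y)^{q-t}\sum_{k\in\mathbb Z}2^{-kt}b^t\min\big\{1,(2^kK(y)/b)^m\big\}\lesssim G(y)^{q-t}K(y)^t ,
\]
because $0<t<m$. H\"older's inequality and the maximal theorem in $L^{q/m}$ finish the proof.
\end{proof}

\end{document}
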